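# When a convergent Birkhoff normal form forces integrability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a real-analytic Hamiltonian near an invariant Lagrangian torus with frequency vector ω, and assume that it has a formal Birkhoff normal form N. If ω = 0 and the leading part of N is non-degenerate, we show that N converges and that an analytic normalizing transformation exists. For arbitrary ω, with no arithmetic condition, we show that an analytic normalizing transformation exists whenever N converges and its Hessian is definite on ω^⊥. This proves a conjecture of de la Llave and Saprykina for definite Hessians, and answers a question of Krikorian for invariant circles of twist maps. For every ω ≠ 0 and every indefinite signature, the conjecture is false.

## 1. Introduction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $\mathcal T_0=\{0\}\times\mathbb T^d$. Let
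$$H(I,\theta)=\omega\cdot I+O(I^2)\tag{1}$$
be real-analytic near $\mathcal T_0$. Denote by $\mathcal F$ the ring of formal power series in $I$ whose coefficients are analytic on $\mathbb T^d$; no common strip of analyticity is required. Such a series *converges* if it is the Taylor series of a function holomorphic near $\mathcal T_0$.

We say that $H$ has the *Birkhoff normal form* (BNF) $N\in\mathbb R[[I]]$ if $H\circ\Psi=N$ for a real formal symplectic map
$$\Psi(I,\theta)=(I+O(I^2),\ \theta+O(I)),\qquad \Psi-\mathrm{id}\in\mathcal F^{2d}.\tag{2}$$
We call $\Psi$ a *normalizing transformation*. A BNF always exists when $\omega$ is Diophantine. For other $\omega$, its existence is an assumption.

### Previous results

- Rüssmann [Rü] and Bruno [Br] obtained an analytic normalization when $\omega$ satisfies a Diophantine-type condition and $N$ is a function of $\omega\cdot I$. See [EFK] for tori and for extensions.
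- De la Llave and Saprykina [LS] obtained one when $\omega=0$ and $N=\phi(N_2)$, where $N_2$ is a non-degenerate quadratic form and $\phi(s)=s+O(s^2)$ is analytic. A related result for families is in [Ll]. In [LS] they conjectured that *every $H$ of the form (1) whose BNF converges and satisfies $\det N''(0)\ne0$ has an analytic normalizing transformation.*
- Krikorian [Kr], using the dichotomy of Pérez-Marco [PM], proved that the BNF generally diverges. For twist maps with a Diophantine invariant circle, he showed that convergence of the BNF makes the complement of the nearby invariant circles unusually small in measure. He asked whether a convergent non-degenerate BNF implies integrability [Kr, §1.1].
- For $d\ge3$, Farré and Fayad [FF] constructed Lyapunov unstable tori with polynomial BNF. The Hessians of their normal forms are degenerate.

### New results

The first theorem removes from the main theorem of [LS] both the special form of $N$ and the assumption that $N$ converges. It also weakens the non-degeneracy condition.

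**Theorem 1.** *Suppose that $H$ has a formal BNF $N=N_\ell+O(I^{\ell+1})$, where $N_\ell$ is homogeneous of degree $\ell\ge2$ and $\det N_\ell''\not\equiv0$. Then $N$ converges, and $H\circ\Phi=N$ for a real-analytic symplectic map $\Phi$ of the form (2).*

The main result covers all frequency vectors: resonant, Liouville and Diophantine.

**Theorem 2.** *Let $d\ge2$ and $\omega\in\mathbb R^d$. Suppose that $H$ has a convergent BNF $N$, and that the quadratic form $N''(0)$ is definite on $\omega^\perp$. Then $H\circ\Phi=N$ for a real-analytic symplectic map $\Phi$ of the form (2).*

**Theorem 3.** *Let $d\ge2$ and $\omega\ne0$, and fix a non-degenerate indefinite signature. There is a real-analytic $H$ of the form (1), with a convergent BNF $N$, such that $N''(0)$ has that signature and $\mathcal T_0$ is Lyapunov unstable. In particular, $H$ has no analytic normalizing transformation.*

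Thus, for a given frequency and a given signature, **the conjecture of [LS] holds if and only if $\omega=0$ or the signature is definite.** Theorem 3 adapts the construction of [FF]. Its new feature is that the energy serves as the parameter, which allows $d=2$.

**Corollary 4.** *Let $f$ be a real-analytic symplectic map near $\mathcal T_0\subset\mathbb R^n\times\mathbb T^n$, $n\ge1$, preserving $\mathcal T_0$. Suppose that a formal symplectic map of the form (2) conjugates $f$ to*
$$f_N(I,\theta)=(I,\theta+2\pi\nabla N(I)),$$
*where $N$ converges and $N''(0)$ is definite. Then $f$ is conjugate to $f_N$ near $\mathcal T_0$ by a real-analytic symplectic map.*

For $n=1$, definiteness is the twist condition, so Krikorian's question has a positive answer for invariant circles. We make no claim about elliptic fixed points.

The proof of Theorem 2 uses an order-raising iteration, as in [Rü] and [LS]. The new ingredient is a positivity estimate (Section 5). Suppose that $N+P$ is formally conjugate to $N$ and that $P$ has order $m$. Up to order about $3m$, the mean of $P$ is the divergence of a vector field that is quadratic in $P$. All resonances contribute *with the same sign* to the even Taylor coefficients of its flux through the level sets of $N-\omega\cdot I$. They cannot cancel, so each is small. This replaces all small-divisor estimates in the iteration.

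## 2. Preliminaries

We write $f_k$ for Fourier coefficients and $\langle f\rangle$ for the mean over $\mathbb T^d$. Put
$$\{f,g\}=\partial_If\cdot\partial_\theta g-\partial_\theta f\cdot\partial_Ig,\qquad L_Ff=\{f,F\},\qquad X_H=(-\partial_\theta H,\partial_IH).$$
We use the following classical results.

**(K1) Kolmogorov's theorem with a parameter** [Ko, Mo]. Let $H_z(y,\theta)=h(y)+O(z)$ be real-analytic in $(z,y,\theta)$. Suppose that $\det h''(y_0)\neq0$ and that $w=\nabla h(y_0)$ is Diophantine. Then $w\cdot\partial_\theta K=X_{H_z}\circ K$ has a solution $K(z,\theta)=(y_0,\theta)+O(z)$ that is analytic near $\{0\}\times\mathbb T^d$.

**(K2) KAM theorem.** Let $H=N(I)+O(I^{40})$, with $H,N$ real-analytic and $\det N''(0)\ne0$. For every $r>0$ there is a set of positive measure of non-resonant vectors $w$ with the following property. The equation $w\cdot\partial_\theta K=X_H\circ K$ has an analytic solution $K:\mathbb T^d\to\{|I|<r\}\times\mathbb T^d$ homotopic to the zero section. (Apply [Pö, Theorem A] on a frequency ball of small radius $\varepsilon$, with Diophantine constant $\varepsilon^2$ and local action radius $\varepsilon^3$.)

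**(P1) Bernstein–Walsh inequality** [Kl]. If $A\subset\mathbb R^d$ is compact and has positive measure, there is $C_A$ such that every polynomial $g$ satisfies $|g|\le C_A^{\deg g}\sup_A|g|$ on the unit ball of $\mathbb C^d$.

**(P2) Two-constants theorem** [Ra]. If $A\subset[0,t/2]$ is compact and has positive length, there is $c>0$ such that $\sup_{|\zeta|\le t/2}|g|\le(\sup_A|g|)^c$ for every $g$ holomorphic and bounded by $1$ on $|\zeta|<t$.

For $\Psi$ as in (2), the operator $f\mapsto f\circ\Psi$ equals $e^{L_\Gamma}$ for a real $\Gamma\in\mathcal F$ of order at least $2$. Indeed, one constructs $\Gamma$ degree by degree. At each step the leading discrepancy is a symplectic vector field vanishing on $\mathcal T_0$, and hence is Hamiltonian.

Write $\Psi=(p,q)$. Formally inverting $\theta\mapsto q(I,\theta)$ gives $p=Y(I,q)$ with $Y\in\mathcal F^d$. We call $Y$ the *graph* of $\Psi$.

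**Lemma 5.** *We have $\langle Y\rangle=I$. If $H\circ\Psi=N$ and $Y$ converges, then $N$ converges and $H\circ\Phi=N$ for a real-analytic symplectic $\Phi$ of the form (2).*

*Proof.* The form $p\,dq-I\,d\theta$ is closed and vanishes on $\mathcal T_0$, so it is exact. Restricting it to fixed $I$ gives $Y=I+\partial_qS$, where we may take $\langle S\rangle=0$ and $S=O(I^2)$. Moreover $H(Y(I,q),q)=N(I)$. If $Y$ converges, then so do $S$ and $N$, and the generating function $I\cdot q+S(I,q)$ defines $\Phi$. ∎

The next lemma is classical in spirit; compare the use of (P1) in [PM].

**Lemma 6.** *Let $f\in\mathcal F$. If the series $f(zy,\theta)$ in $z$ converges near $\{0\}\times\mathbb T^d$ for a set of $y\in\mathbb R^d$ of positive measure, then $f$ converges.*

*Proof.* Let $f^{[a]}$ be the homogeneous part of degree $a$. For some integer $M$, the compact set
$$\{y:\ |y|\le M,\ |f^{[a]}_k(y)|\le M^{a+1}e^{-|k|/M}\text{ for all }a,k\}$$
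has positive measure. By (P1), $|f_k^{[a]}|\le C^{a+1}e^{-|k|/M}$ on the complex unit ball. ∎

## 3. Proof of Theorem 1

Since $H=N\circ\Psi^{-1}=N_\ell+O(I^{\ell+1})$, the family
$$H_z(y,\theta)=z^{-\ell}H(zy,\theta)=N_\ell(y)+O(z)$$
is analytic. Define formal series in $z$ by
$$\Psi_z=(z^{-1}p(zy,\theta),q(zy,\theta)),\qquad \widetilde N_z=z^{-\ell}N(zy),\qquad Y_z=z^{-1}Y(zy,q).$$
Then $\Psi_z$ is symplectic and $H_z\circ\Psi_z=\widetilde N_z$.

Put $\Delta=\det N_\ell''$. When $\Delta(y)\ne0$, let $\eta(z,y)=y+\sum_{n\ge1}\eta_n(y)z^n$ be the formal solution of
$$\nabla\widetilde N_z(\eta)=w:=\nabla N_\ell(y).$$
Then $K=\Psi_z(\eta(z,y),\theta)$ formally solves $w\cdot\partial_\theta K=X_{H_z}\circ K$. Written as a graph over the angle $q$, this formal torus is
$$U(z,y,q)=Y_z(\eta(z,y),q)=\sum_{n\ge0}U_n(y,q)z^n.$$

For almost every $y$, we have $\Delta(y)\neq0$ and $w$ is Diophantine. For such $y$, formal solutions $K=(y,\theta)+O(z)$ are unique up to a $z$-dependent translation of $\theta$. Indeed, if two solutions agree below order $n$, their difference $(\delta y,\delta\theta)$ at order $n$ satisfies
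$$w\cdot\partial_\theta\,\delta y=0,\qquad w\cdot\partial_\theta\,\delta\theta=N_\ell''(y)\,\delta y.$$
So $\delta y$ is constant, and it vanishes by averaging the second equation. Then $\delta\theta$ is constant, and a translation removes it. Translations do not change the graph. By (K1), $U(\cdot,y,\cdot)$ therefore converges for almost every $y$.

The recursion for $\eta$ expresses $N_\ell''\eta_n$ as a sum of products $\eta_{n_1}\cdots\eta_{n_r}$ with polynomial coefficients. In each product $j+\sum n_i=n$ for some $j\ge0$, and either $j\ge1$ or $r\ge2$. By induction, $\Delta^{2n-1}\eta_n$ is a polynomial. Also, $\eta_n$ is homogeneous of degree $n+1$. Hence $\Delta^{2n}U_n$ is a homogeneous polynomial in $y$ of degree $1+n\nu$, where $\nu=1+2\deg\Delta$.

The series $\widetilde U=\sum_n\Delta^{2n}U_n\in\mathcal F^d$ satisfies
$$\widetilde U(zy,q)=z\,U(z^\nu\Delta(y)^2,y,q),$$
so it converges by Lemma 6. Consequently, whenever $\Delta(y_0)\ne0$, the series $U$ is jointly analytic near $\{0\}\times\{y_0\}\times\mathbb T^d$. So is $\eta=\langle U\rangle$. Inverting $y\mapsto\eta(z,y)$ shows that $Y_z(y,q)$ converges for $y$ near $y_0$. Lemmas 6 and 5 finish the proof. ∎

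## 4. The setting for Theorem 2

### Reductions

Replace $H,N$ by $\pm H+\lambda H^2$ and $\pm N+\lambda N^2$. This does not change the normalizing transformations. The Hessian becomes $\pm N''(0)+2\lambda\omega\omega^T$, which is positive definite for a suitable sign and large $\lambda$. So we may assume $N''(0)>0$.

Next, conjugate $H$ by the analytic map generated by a Taylor polynomial of $\Gamma$. We may then also assume
$$H=N+O(I^{40}).$$
In Sections 4 and 5, the positive constants $C,c$ depend only on $d$ and $N$.

### Adapted polar coordinates

Put
$$G=N-\omega\cdot I,\qquad x=\nabla G(I),\qquad B=N''(0)^{1/2}.$$
Let $I=\mathcal I(x)$ be the local inverse of $\nabla G$, and let $\mathbb S\subset\mathbb R^d$ be the unit sphere. For $v\in\mathbb S$,
$$2G(\mathcal I(zBv))=z^2\Big(1+\sum_{j\ge1}g_j(v)z^j\Big),$$
where $g_j$ is a polynomial of degree at most $j+2\le3j$. Set $\zeta=z(1+\sum g_jz^j)^{1/2}$, and let $z=Z(\zeta,v)=\zeta+O(\zeta^2)$ be the inverse function. For small $\zeta>0$, the pairs $(\zeta,v)$ are coordinates on a punctured neighbourhood of $I=0$. In these coordinates,
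$$G=\tfrac12\zeta^2,\qquad x=Z(\zeta,v)Bv,\qquad dI=\zeta^{d-1}\rho(\zeta,v)\,d\zeta\,dv,\tag{3}$$
where $\rho$ is analytic across $\zeta=0$ and $\rho(0,v)>0$.

Let $R_{lr}=v_l\partial_{v_r}-v_r\partial_{v_l}$ be the rotation fields on $\mathbb S$. Differentiating the first two identities in (3) gives
$$\partial_{I_j}=\frac{x_j}{\zeta}\,\partial_\zeta+\frac1\zeta\sum_{l,r}e_{j,r}\,v_lR_{lr},\qquad e_j=\frac{\zeta}{Z}\,B^{-1}\partial_{I_j}\nabla N.\tag{4}$$

Fix $t_*>0$ so small that the following hold for $|\zeta|\le6t_*$, uniformly in $v\in\mathbb S$:

- $Z,\ \zeta/Z,\ I,\ \rho,\ e_j$ are holomorphic in $\zeta$ and bounded;
- $|\partial_\zeta Z-1|\le1/10$;
- $\rho\ge c$ for real $\zeta$.

### An algebra stable under truncation

We will truncate series in $\zeta$. This does not preserve $\mathcal F$, so we enlarge the ring.

Let $\mathcal P_n$ be the space of restrictions to $\mathbb S$ of complex polynomials of degree at most $n$, with $\mathcal P_n=0$ for $n<0$. For $r\in\mathbb Z$, let $\mathcal R^r$ consist of the formal series
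$$f=\sum_a[f]_a(v,\theta)\,\zeta^a,\qquad [f]_a\in\mathcal P_{3a+r}\otimes C^\omega(\mathbb T^d).$$
From now on, *order* means order in $\zeta$.

Clearly $\mathcal R^r\mathcal R^{r'}\subset\mathcal R^{r+r'}$. The equation
$$Z/\zeta=\Big(1+\sum_j g_j\zeta^j(Z/\zeta)^j\Big)^{-1/2}$$
shows inductively that $Z/\zeta$ and its reciprocal lie in $\mathcal R^0$. Hence the components of $x$ and $I$ lie in $\mathcal R^{-2}$. Thus $\mathcal F$ embeds in $\mathcal R:=\mathcal R^0$, and its elements of order at least $2$ lie in $\mathcal R^{-4}$.

By (4), $\partial_{I_j}$ maps $\mathcal R^r$ into $\mathcal R^{r+4}$ and lowers the order by at most one. These derivations commute, being expansions of commuting vector fields. So the Poisson bracket extends to these series.

Let $\mathfrak g$ be the set of real elements of $\mathcal R^{-4}$. They have order at least $2$, and
$$\{\mathcal R,\mathfrak g\}\subset\mathcal R,\qquad\{\mathfrak g,\mathfrak g\}\subset\mathfrak g.$$
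The space $\mathfrak g$ is stable under truncation in $\zeta$, under averaging in $\theta$, and under the operator
$$DF:=\{N,F\}=(\omega+x)\cdot\partial_\theta F.$$

If $F\in\mathfrak g$ has order at least $a$, then $L_F$ raises the order by at least $a-1$. By the Baker–Campbell–Hausdorff formula,
$$\mathcal G=\{e^{L_F}:F\in\mathfrak g\}$$
is a group of Poisson automorphisms, closed under formal limits. By hypothesis, $H\in\mathcal GN$.

### Norms

For $0<t\le t_*$ and $0\le\sigma\le1$, put
$$\|f\|_{t,\sigma}=\sum_{a,k}t^ae^{\sigma|k|}\sup_{v\in\mathbb S}|[f_k]_a(v)|.$$
This norm is submultiplicative, and truncation does not increase it.

Bernstein's inequality for trigonometric polynomials gives $\sup|R_{lr}g|\le n\sup|g|$ for $g\in\mathcal P_n$. Hence, for $f\in\mathcal R$ and $0<\delta\le\sigma$,
$$\|\partial_If\|_{te^{-\delta},\sigma}\le\frac{C}{t\delta}\|f\|_{t,\sigma},\qquad\|\partial_\theta f\|_{t,\sigma-\delta}\le\frac C\delta\|f\|_{t,\sigma}.$$
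To estimate $L_F^nf$, use a loss $\delta=\sigma/4$ for the derivatives of $F$, followed by $n$ losses of $\sigma/(4n)$. Since $n^n\le e^nn!$, this gives
$$\frac1{n!}\|L_F^nf\|_{te^{-\sigma/2},\,\sigma/2}\le\Big(\frac{C\|F\|_{t,\sigma}}{t\sigma^2}\Big)^n\|f\|_{t,\sigma}\qquad(F\in\mathfrak g,\ f\in\mathcal R).\tag{5}$$

We also need a division inequality. For $g\in\mathcal P_n$, $n\ge1$, and $k\in\mathbb Z^d\setminus\{0\}$,
$$\sup_{\mathbb S}|g|\le Cn^d\,\|(k\cdot Bv)\,g\|_{L^2(\mathbb S)}.\tag{6}$$
Indeed, Bernstein's inequality gives $|g|\ge\frac12\sup|g|$ on a cap of radius $1/(2n)$. On at least half of this cap, $|k\cdot Bv|\ge c/n$.

## 5. The positivity estimate

**Proposition 7.** *Let $m\ge40$, $0<t\le t_*$ and $0<\sigma\le1$. Put $m'=\lfloor5m/4\rfloor-1$, so that $m'\ge6m/5$. Suppose that $P\in\mathfrak g$ satisfies*
$$P=O(\zeta^m),\qquad\|P\|_{t,\sigma}\le t^2,\qquad N+P\in\mathcal GN.$$
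*Then there is $F\in\mathfrak g$ with $F=O(\zeta^{m-1})$, $P-DF=O(\zeta^{m'})$, and*
$$t\|F\|_{t,\sigma/4}+\|DF\|_{t,\sigma/4}\le C\,(m/\sigma)^{d+1}\,t^2.$$

*Proof.*

**Step 1: the mean of $P$ is a divergence.** Write $N+P=e^{L_W}N$ with $W\in\mathfrak g$. We may assume $\langle W\rangle=0$. Indeed, $e^{-L_{\langle W\rangle}}$ fixes $N$, and replacing $e^{L_W}$ by $e^{L_W}e^{-L_{\langle W\rangle}}$ raises the order of the mean of the generator. Repeating this converges formally.

We have
$$P=\sum_{n\ge0}\frac{L_W^n\,DW}{(n+1)!}.\tag{7}$$
Since $L_W$ raises the order, $DW$ has the same order as $P$. Moreover
$$(DW)_k=i\,(k\cdot\omega+Z\,k\cdot Bv)\,W_k.\tag{8}$$
For $k\ne0$, the factor multiplying $W_k$ has order at most one for a dense set of $v$. Hence $W=O(\zeta^{m-1})$, and $L_W$ raises the order by at least $m-2$. Now (7) gives
$$P=DW+O(\zeta^{2m-2}),\qquad P=DW+\tfrac12\{P,W\}+O(\zeta^{3m-4}).\tag{9}$$
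Average the second identity and integrate by parts in $\theta$:
$$2\langle P\rangle=\operatorname{div}_IJ+O(\zeta^{3m-4}),\qquad J=\langle P\,\partial_\theta W\rangle.\tag{10}$$

**Step 2: the flux is bounded.** Define the formal series
$$\Theta(\zeta)=\int_{\mathbb S}\rho\;x\cdot J\,dv.$$
Since $\nabla_I\zeta=x/\zeta$, the divergence theorem gives
$$\zeta^{d-1}\int_{\mathbb S}\rho\operatorname{div}_IJ\,dv=\partial_\zeta(\zeta^{d-2}\Theta).$$
This holds for every truncation of $J$, and therefore as an identity of formal series. By (10),
$$(n+d-2)[\Theta]_n=2\Big[\int_{\mathbb S}\rho\,\langle P\rangle\,dv\Big]_{n-2}\qquad(2\le n\le3m-3).$$
Let $2b$ be the even number among $3m-4$ and $3m-3$. Since $\|P\|_{t,\sigma}\le t^2$, we obtain
$$t^{2b}\,|[\Theta]_{2b}|\le Ct^4.\tag{11}$$

For $k\neq0$, define
$$h_k(\zeta,v)=\frac{k\cdot x}{k\cdot\omega+k\cdot x}\quad\text{if }k\cdot\omega\ne0,\qquad h_k=1\quad\text{if }k\cdot\omega=0.$$
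These are power series in $\zeta$. By (8) and (9),
$$i(k\cdot x)W_k=h_kP_k+O(\zeta^{2m-2}).\tag{12}$$
Since $P=O(\zeta^m)$ and $2b<3m-2$, Parseval's identity gives the absolutely convergent sum
$$[\Theta]_{2b}=\sum_{k\ne0}\int_{\mathbb S}[\,h_k\,\rho\,P_kP_{-k}\,]_{2b}\,dv.\tag{13}$$

**Step 3: the poles of $h_k$.** Let $\Sigma_k$ be the open set of $v\in\mathbb S$ for which $h_k(\cdot,v)$ has a pole in $|\zeta|<t$. We claim that this pole $\zeta_k=\zeta_k(v)$ is unique, real and non-zero. We also claim that there is $\mu_k(v)\in[\frac12,2]$ such that, for every power series $f(\zeta)$ with $\sum_a|[f]_a|t^a<\infty$ and every $n\ge0$,
$$\Big|\,t^n[h_kf]_n+\mathbf 1_{\Sigma_k}\,\mu_k\,(t/\zeta_k)^nf(\zeta_k)\Big|\le C\sum_a|[f]_a|\,t^a.\tag{14}$$
The constant is independent of $k,v,n,t$.

If $k\cdot\omega=0$ or $k\cdot Bv=0$, then $h_k$ is $1$ or $0$, and the claim is clear. Otherwise
$$h_k=\frac{Z}{Z-z_0},\qquad z_0=-\frac{k\cdot\omega}{k\cdot Bv}\in\mathbb R\setminus\{0\}.$$

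If $|z_0|\ge3t$, then $|h_k|\le C$ on $|\zeta|\le2t$, so $|[h_k]_j|\le Ct^{-j}$.

Suppose that $|z_0|<3t$. The function $Z$ is real on the real axis and $|\partial_\zeta Z-1|\le1/10$. So $Z=z_0$ has exactly one solution $\zeta_k$ in $|\zeta|\le5t$. It is real, and $0<|\zeta_k|<4t$. The principal part of $h_k$ there is
$$\frac{\mu_k\zeta_k}{\zeta-\zeta_k},\qquad\mu_k=\frac{Z(\zeta_k,v)}{\zeta_k\,\partial_\zeta Z(\zeta_k,v)}\in[\tfrac12,2].$$
Both $h_k$ and its principal part are bounded by $C$ on $|\zeta|=5t$. Cauchy's estimate for their difference gives $|[h_k]_j+\mu_k\zeta_k^{-j}|\le Ct^{-j}$ for $j\ge0$. If $|\zeta_k|\ge t$, the term $\mu_k\zeta_k^{-j}$ can be absorbed in the right side.

In all cases we have therefore shown that, for $j\ge0$,
$$\big|[h_k]_j+\mathbf 1_{\Sigma_k}\mu_k\zeta_k^{-j}\big|\le Ct^{-j}.$$
This also holds for $j<0$, because then $[h_k]_j=0$ and $|\zeta_k|<t$ on $\Sigma_k$. Take $j=n-a$, multiply by $t^n[f]_a$, and sum over $a$. This proves (14).

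**Step 4: positivity.** Put $\pi_k=\sum_at^a\sup_v|[P_k]_a|$. Then $\sum_k\pi_ke^{\sigma|k|}\le t^2$. Because $P$ and $\zeta_k$ are real,
$$(P_kP_{-k})(\zeta_k,v)=|P_k(\zeta_k,v)|^2.$$
Apply (14) to (13) with $f=\rho P_kP_{-k}$. The errors sum to at most $C\sum_k\pi_k^2\le Ct^4$. Together with (11), this yields
$$\sum_{k\ne0}\int_{\Sigma_k}\mu_k\,\rho(\zeta_k,v)\,|P_k(\zeta_k,v)|^2\Big(\frac t{\zeta_k}\Big)^{2b}dv\le Ct^4.$$
Every term is non-negative. Hence, for each $k\ne0$,
$$\int_{\Sigma_k}|P_k(\zeta_k,v)|^2\,|t/\zeta_k|^{2b}\,dv\le Ct^4.\tag{15}$$

**Step 5: recovering decay in $k$.** Since $P=O(\zeta^m)$, on $\Sigma_k$ we also have
$$|P_k(\zeta_k,v)|\,|t/\zeta_k|^m\le\pi_k\le t^2e^{-\sigma|k|}.$$
Let $0\le a\le m'$. Then $2a\le\frac52m-2\le m+b$. As $|t/\zeta_k|>1$ on $\Sigma_k$, the Cauchy–Schwarz inequality and (15) give
$$\int_{\Sigma_k}|P_k(\zeta_k,v)|^2|t/\zeta_k|^{2a}dv\le t^2e^{-\sigma|k|}\int_{\Sigma_k}|P_k(\zeta_k,v)|\,|t/\zeta_k|^{b}dv\le Ct^4e^{-\sigma|k|}.$$
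Now (14) with $f=P_k$ implies
$$t^a\,\|[h_kP_k]_a\|_{L^2(\mathbb S)}\le Ct^2e^{-\sigma|k|/2}\qquad(0\le a\le m').$$

Multiply (12) by $\zeta/Z$, whose norm is bounded by $C$. The left side becomes $i\zeta(k\cdot Bv)W_k$. Since $m'<2m-2$, the last estimate and (6) give
$$t^a\sup_v|[W_k]_a|\le Cm^d\,t\,e^{-\sigma|k|/2}\qquad(a<m').$$

Set $F=\sum_{a<m'}[W]_a\zeta^a\in\mathfrak g$. By (9), $P-DF=O(\zeta^{m'})$. Summing over $a$ and $k$, we get
$$\|F\|_{t,\sigma/4}+\|\partial_\theta F\|_{t,\sigma/4}\le C(m/\sigma)^{d+1}t.$$
Finally, $\|x\|_{t,0}\le Ct$, and $\omega\cdot\partial_\theta F$ is the truncation of $P-x\cdot\partial_\theta F$ below order $m'$. This gives the bound on $DF$. ∎

## 6. Proof of Theorem 2

### The iteration

Put $m_0=40$ and $P^{(0)}=H-N$. Since $H$ and $N$ are both analytic, we can choose $\sigma_0\in(0,1]$ and $t_0\in(0,t_*]$ with $\|P^{(0)}\|_{t_0,\sigma_0}\le t_0^2$. Define
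$$m_{j+1}=m_j',\qquad\sigma_{j+1}=\sigma_j/8,\qquad M_j=C(m_j/\sigma_j)^{d+1},$$
where $C\ge1$ is the constant of Proposition 7. For a small constant $\varepsilon>0$, put
$$\lambda_j=\big(\varepsilon\sigma_j^3/M_j\big)^{1/(m_j-2)},\qquad\tau_j=\lambda_jt_j,\qquad t_{j+1}=\tau_je^{-\sigma_j/8}.$$
We have $40(6/5)^j\le m_j\le40(5/4)^j$, so $\log(1/\lambda_j)=O((j+1)/m_j)$ is summable. Hence $t_j$ decreases to a limit $t_\infty>0$.

Suppose that $P^{(j)}$ satisfies the hypotheses of Proposition 7 with parameters $(m_j,t_j,\sigma_j)$. Let $F$ be the generator given by the proposition, and write $L_j=L_F$. The orders of $F$, $DF$ and $P^{(j)}$ are at least $m_j-1$, $m_j$ and $m_j$. Reducing the radius to $\tau_j$ therefore gives
$$\|F\|_{\tau_j,\sigma_j/4}\le\varepsilon\sigma_j^3\tau_j,\qquad\|P^{(j)}\|_{\tau_j,\sigma_j/4}+\|DF\|_{\tau_j,\sigma_j/4}\le2\varepsilon\tau_j^2.$$
If $\varepsilon$ is small enough, independently of $j$, then (5) yields
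$$\frac1{n!}\|L_j^nf\|_{t_{j+1},\sigma_{j+1}}\le(\sigma_j/2)^n\,\|f\|_{\tau_j,\sigma_j/4}.\tag{16}$$

Define $P^{(j+1)}$ by $N+P^{(j+1)}=e^{-L_j}(N+P^{(j)})$, which again lies in $\mathcal GN$. Explicitly,
$$P^{(j+1)}=e^{-L_j}P^{(j)}-\sum_{n\ge0}\frac{(-L_j)^nDF}{(n+1)!}.$$
This equals $P^{(j)}-DF+O(\zeta^{2m_j-2})$, so its order is at least $m_{j+1}$. By (16), for small $\varepsilon$,
$$\|P^{(j+1)}\|_{t_{j+1},\sigma_{j+1}}\le4\varepsilon\tau_j^2\le t_{j+1}^2.$$
So the induction continues.

The products $e^{-L_j}\cdots e^{-L_0}$ converge formally to some $T\in\mathcal G$ with $TH=N$. By (16) and Fatou's lemma,
$$\|Tf\|_{t_\infty,0}\le\prod_j(1-\sigma_j/2)^{-1}\,\|f\|_{t_0,\sigma_0}\qquad(f\in\mathcal R).\tag{17}$$
The width of the strip in the angles has shrunk to zero, and $T$ is defined only in polar coordinates. It remains to recover analyticity.

### A continuous family of invariant tori

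Put $p=TI$ and $q=T\theta=\theta+u$, where $T\theta$ is defined by the Lie series. The components of $p-I=O(\zeta^2)$ and $u=O(\zeta)$ are real elements of $\mathcal R$. By Taylor's formula, $Tf=f(p,q)$ for $f\in\mathcal F$.

Apply (17) to $I_l$ and to $e^{i\theta_l}$, and take the logarithm of $e^{-i\theta_l}Te^{i\theta_l}=1+O(\zeta)$. This shows that $\|p\|_{t,0}$ and $\|u\|_{t,0}$ are finite for small $t>0$. Hence $\Xi=(p,q)$ defines a continuous map on a real neighbourhood of $\mathcal T_0$, with
$$\Xi(I,\theta)=(I+O(|I|^2),\ \theta+O(|I|)).$$

Since $T$ preserves brackets and $TH=N$, we have
$$Dp=-\partial_\theta H(p,q),\qquad Dq=\partial_IH(p,q).$$
For small $t$, the substitutions on the right converge in the Banach algebra with norm $\|\cdot\|_{t,0}$. At each fixed real $I$, these are thus identities between absolutely convergent Fourier series. It follows that
$$s\longmapsto\Xi(I,\theta+s\nabla N(I))$$
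is an orbit of $X_H$.

### Analyticity

Fix a small $r>0$. The image under $\Xi$ of $\{|I|\le2r\}\times\mathbb T^d$ contains $\{|I|\le r\}\times\mathbb T^d$. To see this for a point $\xi$, apply Brouwer's theorem to $\xi-(\Xi-\mathrm{id})$ on a product of balls in the universal cover.

Let $K$ be a torus given by (K2), with frequency $w$, and write $K(0)=\Xi(I,\theta_0)$. By uniqueness of orbits,
$$K(sw)=\Xi(I,\theta_0+s\nabla N(I))\qquad(s\in\mathbb R).$$
Comparing rotation vectors gives $w=\nabla N(I)$. The line $\mathbb Rw$ is dense in $\mathbb T^d$, so $K(\theta)=\Xi(I,\theta_0+\theta)$. Since $\nabla N$ is a local diffeomorphism, $\Xi(I,\cdot)$ is analytic for a set of $I$ of positive measure.

By Fubini's theorem, there is a set $A\subset\mathbb S$ of positive measure such that, for each $v\in A$, the map $\Xi(\zeta,v,\cdot)$ is analytic for a set of $\zeta\in(0,t/2)$ of positive length.

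Fix $v\in A$, and let $f(\zeta,\theta)$ be a component of $p$ or $u$. Its Fourier coefficients $f_k(\zeta)$ are holomorphic and uniformly bounded on $|\zeta|<t$. For some integer $M$, the compact set
$$\{\zeta\in[0,t/2]:\ |f_k(\zeta)|\le Me^{-|k|/M}\text{ for all }k\}$$
has positive length. By (P2), the $f_k$ decay exponentially in $k$, uniformly on $|\zeta|\le t/2$. Thus, for each $v\in A$, the functions $p$ and $u$ are jointly analytic in $(\zeta,\theta)$ near $\{0\}\times\mathbb T^d$.

### Return to the original formal series

Let $T^0\in\mathcal G$ be composition with a formal normalizing transformation $\Psi$ of the form (2), and let $Y\in\mathcal F^d$ be the graph of $\Psi$. Write $T=e^{L_W}T^0$ with $W\in\mathfrak g$. Then $e^{L_W}N=N$. By (7), $DW=0$, and by (8), $W$ is independent of $\theta$. So $e^{L_W}$ fixes $I$. Applying it to the identity $T^0I=Y(I,T^0\theta)$ gives
$$p=Y(I,q).$$

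For $v\in A$, the map $(\zeta,\theta)\mapsto(Z(\zeta,v),q)$ is analytically invertible near $\{0\}\times\mathbb T^d$. Hence the series $Y(\mathcal I(zBv),q)$ in $z$ converges. By Lemma 6, the series $Y(\mathcal I(By),q)$ in $y$ converges, and therefore so does $Y$. Lemma 5 completes the proof. ∎

## 7. Proof of Theorem 3

After permuting coordinates, assume $\omega_1\ne0$. It suffices to treat $d=2$. Adding $\sum_{l\ge3}(\omega_lI_l\pm I_l^2)$ then gives every dimension and every indefinite signature.

Choose $k_j\in\mathbb Z^2$ with $k_{j,2}\ne0$ so that the numbers
$$E_j=-\omega_2-\omega_1k_{j,1}/k_{j,2}$$
are distinct, satisfy $0<|E_j|<1$, and tend to $0$. The $k_j$ are then pairwise non-parallel, and
$$k_j\cdot(\omega_1,\omega_2+E)=k_{j,2}(E-E_j).$$
Put $c_j=e^{-|k_j|}|E_j|^j$ and $V(\theta)=\sum_jc_j\cos(k_j\cdot\theta)$. By the implicit function theorem, the equation
$$H=\omega_1I_1+(\omega_2+H)I_2+H^3V(\theta),\qquad H(0,\theta)=0,\tag{18}$$
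defines a real-analytic Hamiltonian of the form (1).

**The normal form.** Expand
$$S(E,q)=-E^3\sum_j\frac{c_j\sin(k_j\cdot q)}{k_{j,2}(E-E_j)}$$
as a formal series in $E$. By the choice of $c_j$, all its coefficients are analytic on a common strip. It satisfies
$$\big(\omega_1\partial_{q_1}+(\omega_2+E)\partial_{q_2}\big)S=-E^3V.$$
Let
$$N(I)=\frac{\omega_1I_1+\omega_2I_2}{1-I_2},$$
so that $N=\omega_1I_1+(\omega_2+N)I_2$. For $p=I+\partial_qS(N(I),q)$ we get
$$N=\omega_1p_1+(\omega_2+N)p_2+N^3V(q).$$
Formal uniqueness in (18) gives $H(p,q)=N(I)$. Thus $I\cdot q+S(N(I),q)$ generates a formal normalizing transformation. The BNF $N$ converges, and $\det N''(0)=-\omega_1^2<0$.

**Instability.** Fix $r>0$ such that $H$ is defined and $|I_2+3H^2V|\le1/2$ for $|I|\le r$. Differentiating (18) shows that, on the level $H=E$, the field $X_H$ is the positive multiple $(1-I_2-3E^2V)^{-1}$ of the field
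$$\dot\theta=(\omega_1,\omega_2+E),\qquad\dot I=-E^3\nabla V(\theta).$$

Take $E=E_j$ with $j$ large. Start at a point with $k_j\cdot\theta=\pi/2$, $I_2=0$ and $\omega_1I_1=E_j-E_j^3V(\theta)$. These points lie on $H=E_j$ and approach $\mathcal T_0$ as $j\to\infty$. Along the reparametrized orbit, $k_j\cdot\theta$ is constant, while every other phase $k_i\cdot\theta$ rotates. The time average of $\dot I$ is therefore $E_j^3c_jk_j\ne0$, and the orbit leaves $\{|I|<r\}$.

Hence $\mathcal T_0$ is Lyapunov unstable. An analytic normalizing transformation would make it stable, because the new actions would be conserved. ∎

## 8. Proof of Corollary 4

Normalize $N(0)=0$, and write $f\circ\Psi=\Psi\circ f_N$. For $g=f$ or $g=f_N$, let $M_g$ be the suspension of $g$. It has coordinates $(I,\theta,E,s)$, the identification
$$(I,\theta,E,s+2\pi)\sim(g(I,\theta),E,s),$$
and the symplectic form $dI\wedge d\theta+dE\wedge ds$. We regard $M_g$ as a germ of analytic symplectic manifold along the Lagrangian torus $\{I=0,\ E=0\}$. On the level $E=0$, the Hamiltonian flow of $E$ has return map $g$ to the section $s=0$.

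On $M_{f_N}$, the functions
$$J=I,\qquad J_0=E-N(I),\qquad\varphi=\theta+s\nabla N(I),\qquad\varphi_0=s$$
are action-angle coordinates, and $E=J_0+N(J)$. The Hessian of this function is definite on $(\nabla N(0),1)^\perp$.

The map $\Psi\times\mathrm{id}$ induces a formal symplectic isomorphism $\widehat\Psi:M_{f_N}\to M_f$ preserving $E$. By Weinstein's Lagrangian neighbourhood theorem [We], its restriction to the torus extends to an analytic symplectic isomorphism of germs $\Lambda:M_{f_N}\to M_f$. (The usual proof of that theorem, carried out with an analytic Riemannian metric, gives an analytic map.)

The formal symplectic map $\Lambda^{-1}\widehat\Psi$ fixes the zero section pointwise, so it has the form (2). Hence $E\circ\Lambda$ has the BNF $J_0+N(J)$. Theorem 2 now gives an analytic symplectic isomorphism $M_{f_N}\to M_f$ that preserves $E$ and agrees with $\widehat\Psi$ on the torus.

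Within $E=0$, this isomorphism sends the section $s=0$ to a transversal containing $\mathcal T_0\times\{s=0\}$. Projecting that transversal along the flow to $s=0$ gives an analytic symplectic conjugacy between $f_N$ and $f$. ∎

## References

[Br] A. D. Bruno, *Analytical form of differential equations*, Trans. Moscow Math. Soc. 25 (1971) and 26 (1972).

[EFK] L. H. Eliasson, B. Fayad, R. Krikorian, *Around the stability of KAM tori*, Duke Math. J. 164 (2015).

[FF] G. Farré, B. Fayad, *Instabilities for analytic quasi-periodic invariant tori*, arXiv:1912.01575.

[Kl] M. Klimek, *Pluripotential Theory*, Oxford University Press, 1991.

[Ko] A. N. Kolmogorov, *On conservation of conditionally periodic motions for a small change in Hamilton's function*, Dokl. Akad. Nauk SSSR 98 (1954), 527–530.

[Kr] R. Krikorian, *On the divergence of Birkhoff normal forms*, Publ. Math. IHÉS 135 (2022), 1–181; arXiv:1906.01096.

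[Ll] R. de la Llave, *On necessary and sufficient conditions for uniform integrability of families of Hamiltonian systems*, Pitman Res. Notes Math. Ser. 362 (1996).

[LS] R. de la Llave, M. Saprykina, *Convergence of the Birkhoff normal form sometimes implies convergence of a normalizing transformation*, arXiv:2103.13535.

[Mo] J. Moser, *Convergent series expansions for quasi-periodic motions*, Math. Ann. 169 (1967), 136–176.

[PM] R. Pérez-Marco, *Convergence or generic divergence of the Birkhoff normal form*, Ann. of Math. 157 (2003), 557–574.

[Pö] J. Pöschel, *A lecture on the classical KAM theorem*, Proc. Sympos. Pure Math. 69 (2001); arXiv:0908.2234.

[Ra] T. Ransford, *Potential Theory in the Complex Plane*, Cambridge University Press, 1995.

[Rü] H. Rüssmann, *Über die Normalform analytischer Hamiltonscher Differentialgleichungen in der Nähe einer Gleichgewichtslösung*, Math. Ann. 169 (1967), 55–72.

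[We] A. Weinstein, *Symplectic manifolds and their Lagrangian submanifolds*, Adv. Math. 6 (1971), 329–346.
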